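\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[left=30mm, top=25mm, right=30mm, bottom=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\jj}{\mathbf{j}}

\title{The Brauer--Manin obstruction for isotrivial curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that over a global function field, the rational points of an isotrivial curve of genus at least $2$ are dense in its Brauer--Manin set. This was the remaining case for curves of genus at least $2$ over these fields. The argument also proves the adelic Mordell--Lang conjecture of Poonen and Voloch for isotrivial abelian varieties, and Skolem's conjecture over global function fields.
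\end{abstract}

\section{Introduction}
This note completes the proof of the following theorem. We write $C(\A_K)^{\Br}$ for the set of adelic points of $C$ that are orthogonal to $\Br(C)$, and a bar for closure in the adelic topology.

\begin{theorem}
\label{main}
Let $K$ be a global function field, and let $C$ be a smooth, projective, geometrically integral curve over $K$ of genus at least $2$. Then $C(\A_K)^{\Br}=\overline{C(K)}$.
\end{theorem}

The question comes from work of Scharaschkin \cite{Sch99} and Skorobogatov \cite{Sko01} over number fields, where it is open; see also \cite{Sto07}. Poonen and Voloch \cite{PV10} proved the equality when the Jacobian of $C$ has no isotrivial factor and has finitely many separable $p$-power torsion points. Creutz and Voloch \cite{CV23} extended it to all non-isotrivial curves. For a constant curve, they proved it when the genus of $K$ is smaller than the genus of $C$ \cite{CV22}. To our knowledge the general isotrivial case was open, even for constant curves. That is the case we prove, and we quote \cite{CV23} for the other one.

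We deduce Theorem \ref{main} from a regularity theorem for profinite points. Let $k=\mathbb{F}_q$ be the field of constants of $K$, let $G$ be a semiabelian variety over $k$, and let $F$ be its $q$-power Frobenius endomorphism. If $\Gamma\le G(K)$ is finitely generated, then an element $\phi$ of the profinite completion $\widehat\Gamma$ defines a local point $\phi_v\in G(\OO_v)$ at almost every place $v$.

\begin{theorem}
\label{regularity}
Let $\Gamma\le G(K)$ be a finitely generated subgroup with $F\Gamma\subseteq\Gamma$, and let $X$ be a closed subscheme of $G_K$. Assume that $\phi\in\widehat\Gamma$ satisfies $\phi_v\in X(K_v)$ for all but finitely many $v$. Then $\phi$ lies in the closure of $X(K)\cap\Gamma$ in $\widehat\Gamma$.
\end{theorem}

The statement of Theorem \ref{regularity} is motivated by Hanany's proof \cite{Han26}, building on work of Liu, that profinite isomorphisms of hyperbolic $3$-manifold groups are regular. Its core is a statement of the same shape for finite subschemes of $\Gm$ over a number field. Let $\alpha$ be an algebraic number which is not a root of unity, and let $\mu\in\widehat\Z^\times$. If $t\mapsto t^\mu$ preserves the ideal in $\widehat\Z[[\widehat\Z]]$ of an integer polynomial vanishing at $\alpha$, then $\mu=\pm1$. Hanany uses Schinzel's theorem on primitive divisors \cite{Sch74} to pass to a prime at which $\alpha$ has a prescribed order, so that $\mu$ acts there as an integer. The comparison at this prime leaves a torsion error of bounded order. He absorbs the error by prescribing an order that is a large multiple of the bound.

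We absorb a bounded error in the same way. Our analogue of the prescribed order is the endomorphism $F^m(F^n-1)$, and its prime divisors are the places of degree dividing $n$. The transcendence theorem of Mahler used in \cite{Han26} does not apply when $X$ has positive dimension. Our proof rests on the box principle, applied to the Frobenius orbit of $\phi$, and B\'ezout's theorem.

\begin{remark}
The closure in Theorems \ref{main} and \ref{regularity} cannot be omitted. If $C$ is constant and $x\in C(K)$ is non-constant, then the points $F^{n!}x$ converge to an adelic point that is not rational.
\end{remark}

Poonen and Voloch conjectured the following statement for all abelian varieties over global fields \cite[Conjecture C]{PV10}. Their theorem towards it excludes isotrivial factors.

\begin{corollary}
\label{adelicML}
Let $A$ be an isotrivial abelian variety over a global function field $K$, and let $X\subseteq A$ be a closed subscheme. Then $X(\A_K)\cap\overline{A(K)}=\overline{X(K)}$.
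\end{corollary}

For tori we obtain the function field form of Skolem's conjecture on exponential equations \cite{Sko37}. Sun \cite{Sun13}, \cite{Sun14} proved it under additional hypotheses on the equations. Over number fields it is known when the group has rank one \cite{BBL13}, and it is open in general.

\begin{corollary}
\label{skolem}
Let $R$ be the ring of $S$-integers of a global function field, where $S$ is finite and non-empty, and let $\Gamma$ be a subgroup of $(R^\times)^s$. Suppose that a system of Laurent polynomial equations over $R$ has a solution in $\Gamma$ modulo every non-zero ideal of $R$. Then it has a solution in $\Gamma$.
\end{corollary}

\subsection{Structure of the note}
Section \ref{prelim} collects facts about degrees and subvarieties, and states the two arithmetic results that we quote. Section \ref{proof} contains the proofs of Theorem \ref{regularity}, Corollary \ref{adelicML} and Theorem \ref{main}. In Section \ref{applications} we prove Corollary \ref{skolem}, and determine the Frobenius-equivariant maps between curves over a finite field that respect linear equivalence.

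\section{Preliminaries}
\label{prelim}
Throughout, $U$ is a smooth affine curve over $k$ with function field $K$, and $p$ is the characteristic. We identify closed points of $U$ with places, and finite subschemes of $U$ with effective divisors. The completed local ring at $v$ is $\OO_v$, with maximal ideal $\mm_v$.

The $q$-power Frobenius $F$ commutes with every $k$-morphism. If $X\subseteq G$ is a closed subscheme defined over $k$ and $x\in G(K)$, then $x\in X(K)$ if and only if $Fx\in X(K)$. A finitely generated subgroup $\Gamma\le G(K)$ lies in $G(U)$ for some $U$. For $v\in U$ the group $G(\OO_v)$ is profinite, so $\Gamma\to G(\OO_v)$ extends to $\widehat\Gamma=\Gamma\otimes\widehat\Z$. This is the map $\phi\mapsto\phi_v$.

Each quasi-projective $k$-variety $V$ below comes with a fixed embedding in a projective space, and products carry the Segre embedding. For $x\in V(K)$, let $\deg x$ be the degree of the pullback of $\OO(1)$ to the complete curve with function field $K$. Thus $\deg(x,y)=\deg x+\deg y$. If $B$ is a form, then $\ord_vB(x)$ is computed in coordinates for $x$ that are primitive at $v$. We say that $x$ is \emph{defined along} a finite subscheme $Z\subset U$ if $x\in V(\OO_v)$ for all $v\in Z$.

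\begin{lemma}
\label{degrees}
Let $x\in V(K)$. The constants below do not depend on $x$.
\begin{enumerate}
\item[(a)] If $\pi\colon V\to V'$ is a $k$-morphism, then $\deg\pi(x)\le c_\pi\deg x$.
\item[(b)] If $B$ is a form of degree $b$ over $k$ and $B(x)\ne0$, then $\sum_v\ord_vB(x)\cdot\deg v=b\deg x$.
\item[(c)] Let $W\subseteq V$ be a closed $k$-subscheme. There is $c_W>0$ with the following property. If $x$ is defined along $Z$, $x|_Z\in W(Z)$ and $\deg Z>c_W\deg x$, then $x\in W(K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), cover $V$ by finitely many open sets on which $\pi$ is given by forms over $k$. Part (b) computes the degree of the divisor of a section of $x^*\OO(b)$. For (c), apply (b) to finitely many forms defining $W$.
\end{proof}

\begin{lemma}
\label{height}
Assume that the toric part of $G$ is split. Then $G(U)$ is finitely generated. There are a constant $c_0$ and a continuous function $h\colon G(U)\otimes\R\to[0,\infty)$, vanishing exactly at $0$, such that
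$$h(\theta\pm\theta')\le 2h(\theta)+2h(\theta'),\qquad h(F\theta)=q\,h(\theta),\qquad \deg\gamma\le c_0(h(\gamma)+1)$$
for all $\theta,\theta'\in G(U)\otimes\R$ and $\gamma\in G(U)$.
\end{lemma}
\begin{proof}
The group $G$ is an extension of an abelian variety $A$ by $\Gm^s$, and its class lies in the finite group $A^\vee(k)^s$. Hence there is an isogeny $\rho\colon A\times\Gm^s\to G$. The group $M=A(K)\times(\OO(U)^\times)^s$ is finitely generated, by the Mordell--Weil and unit theorems. Multiplication by some positive integer on $G$ factors through $\rho$. It follows that $\rho\colon M\to G(U)$ has finite kernel and cokernel, and identifies $M\otimes\R$ with $G(U)\otimes\R$.

Embed $A$ by a symmetric line bundle, and embed $\Gm$ in $\PP^1$. Then $\deg$ extends to a positive definite quadratic form on $A(K)\otimes\R$, and to a norm on $\OO(U)^\times\otimes\R$. Let $h$ be the sum of these functions over the factors of $M$. The first two properties are immediate. For the third, write $\gamma=\rho(\gamma')+\gamma''$ with $\gamma''$ in a fixed finite set, and apply Lemma \ref{degrees}(a) to $\rho$ and to addition.
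\end{proof}

The next lemma is a form of a standard fact about the Faltings--Zhang map; compare \cite{Zha98}.

\begin{lemma}
\label{difference}
Let $X\subseteq G$ be a geometrically integral closed $k$-subvariety whose scheme-theoretic stabiliser is trivial. Then for some $r\ge2$ the morphism
$$\alpha\colon X^r\to G^{r-1},\qquad (x_1,\dots,x_r)\mapsto(x_2-x_1,\dots,x_r-x_1)$$
is birational onto the closure of its image.
\end{lemma}
\begin{proof}
Let $x_1,x_2,\dots$ be independent generic points of $X$, with coordinates in an algebraically closed field. The fibre of $\alpha$ through $(x_1,\dots,x_r)$ is isomorphic to the scheme $T_r=\bigcap_{i\le r}(X-x_i)$. By the Noetherian property, $T_r=T_{r+1}$ for some $r\ge2$. Then $T_r+x_{r+1}\subseteq X$, and $x_{r+1}$ is generic over the field $k(x_1,\dots,x_r)$, over which $T_r$ is defined. Since $X$ is geometrically integral, addition maps all of $T_r\times X$ into $X$. So $T_r$ lies in the stabiliser, and the geometric generic fibre of $\alpha$ is one reduced point.
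\end{proof}

\begin{lemma}
\label{graphs}
Let $X$ be a geometrically integral $k$-variety and let $W\subsetneq X^r$ be closed. There is $L\ge1$ such that, whenever $j_1\ge0$ and $j_{i+1}-j_i\ge L$ for all $i$, the closed set
$$\{x\in X:(F^{j_1}x,\dots,F^{j_r}x)\in W\}$$
is not all of $X$.
\end{lemma}
\begin{proof}
We may assume that $X$ is affine. Choose a finite surjective $k$-morphism $X\to\A^d$. The image of $W$ in $(\A^d)^r$ has dimension less than $dr$, so a non-zero polynomial $Q(t_1,\dots,t_r)$ vanishes on it, where each $t_i$ is a $d$-tuple of variables. Choose $L$ with $q^L>\deg Q$. The substitution $t_i=t^{q^{j_i}}$ takes distinct monomials of $Q$ to distinct monomials. Hence $Q(t^{q^{j_1}},\dots,t^{q^{j_r}})\ne0$, which proves the lemma.
\end{proof}

The last two results of this section are needed only for Theorem \ref{main}. The first combines Milne's finiteness theorem for the Tate--Shafarevich group \cite{Mil68} with the Cassels--Tate dual exact sequence of Gonz\'alez-Avil\'es and Tan \cite{GT07}. See \cite[Section 4]{PV10} for the comparison with the Brauer--Manin pairing.

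\begin{theorem}
\label{duality}
Let $A$ be a constant abelian variety over $K$. Then $\widehat{A(K)}\to A(\A_K)$ is injective, and its image is $A(\A_K)^{\Br}$.
\end{theorem}

The second is the main theorem of Creutz and Voloch \cite{CV23}.

\begin{theorem}
\label{nonisotrivial}
If the curve $C$ of Theorem \ref{main} is not isotrivial, then $C(\A_K)^{\Br}=C(K)$.
\end{theorem}

\section{Proof of regularity}
\label{proof}
Until the end of the proof of Proposition \ref{core}, we assume that the toric part of $G$ is split, and we fix a subgroup $\Gamma\le G(U)$ with $F\Gamma\subseteq\Gamma$. For $m,n\ge1$ put
$$P=F^m(F^n-1),\qquad |P|=q^{m+n},\qquad Z_P=q^m\sum_{v\in U,\ \deg v\mid n}v .$$
The following lemma is loosely analogous to Schinzel's theorem. It provides places at which $\Gamma$ has a prescribed annihilator.

\begin{lemma}
\label{annihilator}
\begin{enumerate}
\item[(a)] The endomorphism $P$ kills $G(Z_P)$.
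\item[(b)] The endomorphisms $F$ and $P$ are invertible on $\Gamma\otimes\R$. In particular, $F\Gamma$ and $P\Gamma$ have finite index in $\Gamma$.
\item[(c)] Let $\Gamma'\le\Gamma$ have finite index, with $F\Gamma'\subseteq\Gamma'$. Then $P\Gamma\subseteq\Gamma'$ whenever $m$ is sufficiently large and $n$ is sufficiently divisible.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\deg v\mid n$ and $a\in\OO_v$, then $a^{q^n}-a\in\mm_v$, so $a^{q^{m+n}}\equiv a^{q^m}$ modulo $\mm_v^{q^m}$. This gives (a). If $P\theta=0$, then $q^{m+n}h(\theta)=q^mh(\theta)$ and so $\theta=0$. This gives (b), as $F$ divides $P$. For (c), the powers of $F$ on the finite group $\Gamma/\Gamma'$ are eventually periodic.
\end{proof}

So on $Z_P$, a profinite point $\phi$ agrees with any $\gamma\in\Gamma$ that is congruent to it modulo $P\widehat\Gamma$. Now $\deg Z_P$ is about $|P|$, and one can choose $\gamma$ of degree $O(|P|)$. This misses the range of B\'ezout's theorem only by a constant factor, which the next lemma recovers.

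\begin{lemma}
\label{box}
For every $\varepsilon>0$ there is an integer $N$ with the following property. Whenever $|P|$ is sufficiently large, $\Gamma$ can be partitioned into $N$ classes so that the difference of any two elements of a class is congruent modulo $P\Gamma$ to an element of degree at most $\varepsilon|P|$.
\end{lemma}
\begin{proof}
Let $\mathbb{T}$ be the quotient of $\Gamma\otimes\R$ by the image of $\Gamma$. It is compact. So we can partition it into finitely many pieces, say $N$, such that every difference of two points of a piece has a representative $\theta$ with $h(\theta)\le\varepsilon/(8c_0)$. This partition does not depend on $P$.

Classify $\gamma\in\Gamma$ by the piece that contains $P^{-1}\gamma$. If $\gamma,\gamma'$ are in the same class, then there is $\beta\in\Gamma$ such that $\lambda=\gamma-\gamma'-P\beta$ has image $P\theta$ in $\Gamma\otimes\R$, with $\theta$ as above. By Lemma \ref{height}, $h(P\theta)\le4|P|\,h(\theta)$. Therefore $\deg\lambda\le\varepsilon|P|/2+c_0$, which is at most $\varepsilon|P|$ for large $|P|$.
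\end{proof}

We use this twice. The first use turns agreement on a positive proportion of $Z_P$ into a global congruence, up to an error of bounded order.

\begin{lemma}
\label{comparison}
For every $\delta>0$ there are an integer $c\ge1$ and $\eta>0$ such that the following holds whenever $|P|$ is sufficiently large. Let $\gamma\in\Gamma$, and let $f\in G(K)$ satisfy $\deg f\le\eta|P|$. Suppose that $f$ is defined along a subscheme $Z\subseteq Z_P$ with $\deg Z\ge\delta|P|$, and that $f|_Z=\gamma|_Z$. Then $c(f-\gamma)\in P\Gamma$.
\end{lemma}
\begin{proof}
By Lemma \ref{degrees}(a) and (c), there is $\varepsilon>0$ with the following property: if $x,y\in G(K)$ have degree at most $\varepsilon|P|$ and agree on a subscheme of degree at least $\delta|P|$, then $x=y$. Take $N$ from Lemma \ref{box}. By Lemma \ref{degrees}(a), we can choose $\eta$ so that $\deg f\le\eta|P|$ implies $\deg(af)\le\varepsilon|P|$ for $1\le a\le N$.

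Two of the multiples $0,\gamma,\dots,N\gamma$ lie in the same class. Hence $a\gamma=\lambda+P\beta$ with $1\le a\le N$, $\beta\in\Gamma$ and $\deg\lambda\le\varepsilon|P|$. Since $P\beta$ vanishes on $Z$, the points $af$ and $\lambda$ agree on $Z$, and so they are equal. Thus $a(f-\gamma)=-P\beta$, and we take $c=N!$.
\end{proof}

The second use is the main step. We cannot make a Frobenius twist of $\phi$ small directly. We make the differences of several twists small, and then recover one twist from the differences by Lemma \ref{difference}.

\begin{proposition}
\label{core}
Let $X\subseteq G$ be a geometrically integral closed $k$-subvariety with trivial scheme-theoretic stabiliser. Let $\phi\in\widehat\Gamma$, and put $\Sigma=\{v\in U:\phi_v\in X(\OO_v)\}$. Assume that:
\begin{enumerate}
\item[(i)] there is $\delta>0$ such that $\sum_{v\in\Sigma,\ \deg v\mid n}\deg v\ge2\delta q^n$ for infinitely many factorials $n$;
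\item[(ii)] no proper closed subset of $X$ contains the $K_v$-point $\phi_v$ for every $v\in\Sigma$.
\end{enumerate}
Then for some $t\in G(k)$, the point $\phi$ lies in the closure of $(X-t)(K)\cap\Gamma$.
\end{proposition}
\begin{proof}
We first fix constants that do not depend on $P$. Take $r$ and $\alpha$ from Lemma \ref{difference}, and let $Y\subseteq G^{r-1}$ be the closure of $\alpha(X^r)$. The first coordinate of $\alpha^{-1}$ is a rational map from $Y$ to $X$. So there are forms $B_0,\dots,B_l$ of a common degree $b\ge1$, and a form $E$ that is non-zero on $Y$, all over $k$, such that $B=(B_0:\dots:B_l)$ is a morphism $Y\cap\{E\ne0\}\to X$ with $B\circ\alpha=\mathrm{pr}_1$. As $X^r$ is integral, the identities
\begin{equation}
\label{minors}
\xi_a\,B_{a'}(\alpha(\mathbf{x}))=\xi_{a'}\,B_a(\alpha(\mathbf{x}))
\end{equation}
hold on all of $X^r$. Here $(\xi_0:\dots:\xi_l)$ are the coordinates of the first entry of $\mathbf{x}\in X^r$.

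Take $L$ from Lemma \ref{graphs} for the closed set $\{E\circ\alpha=0\}\subsetneq X^r$. Take $c$ and $\eta$ from Lemma \ref{comparison} for $\delta$. Choose $\varepsilon>0$ with
$$c_Y\,r\varepsilon<2\delta,\qquad b\,r\varepsilon\le\min(\eta,\delta),$$
where $c_Y$ is the constant of Lemma \ref{degrees}(c). Take $N$ from Lemma \ref{box} for $\varepsilon$, and put $J=rNL$.

Let $\mathcal{J}$ be the finite set of increasing $r$-tuples $\jj=(j_1,\dots,j_r)$ with entries in $\{L,2L,\dots,J\}$. For $\jj\in\mathcal{J}$ and $v\in\Sigma$, write
$$\mathbf{x}_{\jj,v}=(F^{j_1}\phi_v,\dots,F^{j_r}\phi_v)\in X^r(\OO_v).$$
By Lemma \ref{graphs} and (ii), for every $\jj$ there is $v_\jj\in\Sigma$ with $E(\alpha(\mathbf{x}_{\jj,v_\jj}))\ne0$.

Now let $e\ge1$ be arbitrary. Choose $m$ large, and $n$ a large factorial as in (i), so that Lemmas \ref{box} and \ref{comparison} apply, so that
\begin{equation}
\label{modulus}
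P\Gamma\subseteq ce\,F^J\Gamma,
\end{equation}
and so that for every $\jj\in\mathcal{J}$ we have $\deg v_\jj\mid n$ and $q^m>\ord_{v_\jj}E(\alpha(\mathbf{x}_{\jj,v_\jj}))$. This is possible by Lemma \ref{annihilator}. Choose $\gamma\in\Gamma$ with $\gamma\equiv\phi$ modulo $P\widehat\Gamma$.

Among the $rN$ terms $F^L\gamma,F^{2L}\gamma,\dots,F^J\gamma$, some $r$ lie in one class of Lemma \ref{box}. So there are $\jj\in\mathcal{J}$ and $\lambda=(\lambda_2,\dots,\lambda_r)\in\Gamma^{r-1}$ with
$$\lambda_i\equiv F^{j_i}\gamma-F^{j_1}\gamma\pmod{P\Gamma},\qquad \deg\lambda\le r\varepsilon|P|.$$
Let $Z$ be the part of $Z_P$ supported on $\Sigma$. By (i), $\deg Z\ge2\delta|P|$. By Lemma \ref{annihilator}(a),
\begin{equation}
\label{congruence}
\lambda\equiv\alpha(\mathbf{x}_{\jj,v})\pmod{\mm_v^{q^m}}\qquad\text{for all }v\in Z .
\end{equation}
Thus $\lambda|_Z\in Y(Z)$. Since $\deg Z>c_Y\deg\lambda$, Lemma \ref{degrees}(c) gives $\lambda\in Y(K)$. Moreover $E(\lambda)\ne0$, by \eqref{congruence} at $v=v_\jj$. We therefore obtain a point
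$$f=B(\lambda)\in X(K),\qquad \deg f\le b\deg\lambda\le\eta|P|.$$

Next we compare $f$ with $F^{j_1}\gamma$. Put $w_v=\min_a\ord_vB_a(\lambda)$. By Lemma \ref{degrees}(b),
$$\sum_vw_v\deg v\le b\deg\lambda\le\delta|P|.$$
Let $v\in Z$ with $w_v<q^m$, and let $(\xi_a)$ be primitive coordinates of $F^{j_1}\phi_v$. By \eqref{minors} and \eqref{congruence}, we have $\xi_aB_{a'}(\lambda)\equiv\xi_{a'}B_a(\lambda)$ modulo $\mm_v^{q^m}$. Dividing by the $w_v$-th power of a uniformiser gives
$$f\equiv F^{j_1}\phi_v\equiv F^{j_1}\gamma\pmod{\mm_v^{q^m-w_v}}$$
as points of $\PP^l$. In particular the reduction of $f$ lies in $G$, so $f\in G(\OO_v)$. Hence $f$ and $F^{j_1}\gamma$ agree on a subscheme of $Z$ of degree at least $2\delta|P|-\delta|P|=\delta|P|$.

By Lemma \ref{comparison} and \eqref{modulus}, there is $\beta\in\Gamma$ with $c(f-F^{j_1}\gamma)=ce\,F^{j_1}\beta$. So $f=F^{j_1}(\gamma+e\beta)+t$ with $ct=0$. Torsion points of $G(K)$ are constant, so $t\in G(k)$ and $Ft=t$. Then $F^{j_1}(\gamma+e\beta+t)=f\in X(K)$, and therefore
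$$\gamma+e\beta\in(X-t)(K)\cap\Gamma,\qquad \gamma+e\beta\equiv\phi\pmod{e\widehat\Gamma}.$$
As $G(k)$ is finite, one value of $t$ occurs for infinitely many factorials $e$. This $t$ has the required property.
\end{proof}

It remains to remove the torsion error $t$, and to exclude the possibility that $\phi$ lies on different components of $X$ at different places. These correspond to the root of unity and to the independent local signs in \cite{Han26}. One minimality argument deals with both.

\begin{proof}[Proof of Theorem \ref{regularity}]
Assume first that $X$ is defined over $k$. We may replace $k$ by a finite extension $k'$, the field $K$ by $k'K$, and $F$ by the corresponding power. This preserves the hypotheses and does not change the conclusion.

Consider the closed subsets of $X_{\overline k}$ which, after some such extension, contain $\phi_v$ for almost all $v$. This family is closed under finite intersections, so it has a smallest member $X_0$. Enlarge $k$ so that the components of $X_0$ are defined over $k$ and the toric part of $G$ is split. Give $X_0$ its reduced structure, and choose $U$ so that $\Gamma\le G(U)$ and $\phi_v\in X_0(\OO_v)$ for all $v\in U$.

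Each $\phi_v$ lies on a component of $X_0$. For large $n$ we have
$$\sum_{v\in U,\ \deg v\mid n}\deg v=\#U(\mathbb{F}_{q^n})\ge q^n/2 .$$
So some component $X_1$ satisfies condition (i) of Proposition \ref{core}. It satisfies (ii) by the minimality of $X_0$.

Let $H$ be the scheme-theoretic stabiliser of $X_1$, and let $\pi\colon G\to G'=G/H$ be the quotient map. Then $G'$ is semiabelian with split toric part. The subvariety $X'=X_1/H$ is geometrically integral, has trivial stabiliser, and satisfies $\pi^{-1}(X')=X_1$. Thus Proposition \ref{core} applies to $X'$, $\pi\Gamma$ and $\pi\phi$. It gives $t\in G'(k)$ such that $\pi\phi$ is a limit of points of $(X'-t)(K)\cap\pi\Gamma$.

It follows that $\pi\phi_v\in(X'-t)(\OO_v)$ for \emph{every} $v\in U$. By minimality, $X_1\subseteq X_0\subseteq\pi^{-1}(X'-t)$. Hence $X'\subseteq X'-t$, so $t$ stabilises $X'$, and $t=0$.

Given $e\ge1$, choose $\gamma\in\Gamma$ with $\gamma\equiv\phi$ modulo $e\widehat\Gamma$. We have shown that $\pi\gamma+e\,\pi\beta\in X'(K)$ for some $\beta\in\Gamma$. Then $\gamma+e\beta\in X_1(K)\subseteq X(K)$. This proves the theorem when $X$ is defined over $k$.

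Now let $X\subseteq G_K$ be arbitrary. Choose $U$ with $\Gamma\le G(U)$, and choose $z\in K\setminus k$. After shrinking $U$, there are units $u_1=z$, $u_2=1-z$, $u_3,\dots,u_s$ of $\OO(U)$ that define a closed immersion $u\colon U\to\Gm^s$. Let $\mathcal{X}$ be the schematic closure of $X$ in $G\times_kU$, viewed as a closed $k$-subscheme of $G\times\Gm^s$. For a point $x$ of $G$ over $K$ or $K_v$, we have $x\in X$ if and only if $(x,u)\in\mathcal{X}$.

The group $\Gamma\times u^{\Z}$ is stable under $F$. We apply the first case to $\mathcal{X}$ and to $(\phi,u)$. For every $e\ge1$ we get a point $(\gamma,u^a)\in\mathcal{X}(K)$ with $\gamma\in\Gamma$, $\gamma\equiv\phi$ modulo $e\widehat\Gamma$, and $a\equiv1\pmod p$. Since $u^a$ lies on $u(U)$, we have
$$z^a+(1-z)^a=1\quad\text{in }k(z).$$
If $a<0$, the left side has a pole at $z=0$. If $a>1$, its coefficient of $z$ is $-a\ne0$. Therefore $a=1$ and $\gamma\in X(K)$.
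\end{proof}

\begin{proof}[Proof of Corollary \ref{adelicML}]
We use Chow's theorem that homomorphisms of abelian varieties are unchanged by primary extensions of the base field. It provides a finite Galois extension $K'/K$, with field of constants $k'$, and an isomorphism $\iota\colon A_{K'}\to(A_0)_{K'}$ with $A_0$ defined over $k'$. Let $F$ be the Frobenius of $A_0$ over $k'$. For $\sigma\in\Gal(K'/K)$, the map $\iota\circ({}^\sigma\iota)^{-1}$ is an isomorphism of constant abelian varieties. By Chow's theorem again it is defined over $k'$, so it commutes with Frobenius. Hence $\iota^{-1}F\iota$ descends to $K$, and $\Gamma=\iota(A(K))$ is stable under $F$.

By compactness, $\overline{A(K)}$ is the image of $\widehat{A(K)}$ in $A(\A_K)$. Theorem \ref{regularity}, applied over $K'$, now gives $X(\A_K)\cap\overline{A(K)}\subseteq\overline{X(K)}$. The opposite inclusion is clear.
\end{proof}

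\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{nonisotrivial}, we may assume that $C$ is isotrivial. Then so is its Jacobian $A$. The set $C(\A_K)^{\Br}$ is closed and contains $C(K)$, so it is enough to show that every $x\in C(\A_K)^{\Br}$ lies in $\overline{C(K)}$.

Choose a finite Galois extension $K'/K$, with group $\Delta$, such that $A_{K'}$ is constant and $C$ has a $K'$-point $y$. Corestriction from $\Br(C_{K'})$ to $\Br(C)$ shows that $x$ lies in $C(\A_{K'})^{\Br}$. By Theorem \ref{duality}, the point $x-y\in A(\A_{K'})$ comes from a unique $\phi\in\widehat{A(K')}$.

Since $x$ is fixed by $\Delta$, we have $\sigma y-y=\phi-\sigma\phi$ for $\sigma\in\Delta$. The ring $\widehat\Z$ is flat over $\Z$, and the group $H^1(\Delta,A(K'))$ is finite. Hence
$$H^1(\Delta,\widehat{A(K')})=H^1(\Delta,A(K')),\qquad \widehat{A(K')}^{\,\Delta}=\widehat{A(K)} .$$
So there is $\beta\in A(K')$ with $\sigma y-y=\beta-\sigma\beta$ for all $\sigma$. The degree one divisor class $y+\beta$ is then fixed by $\Delta$, and it defines an embedding $C\to A$ over $K$. This embedding sends $x$ to $\phi-\beta$, which is fixed by $\Delta$ and so lies in $\widehat{A(K)}$. Thus $x\in C(\A_K)\cap\overline{A(K)}$, and Corollary \ref{adelicML} finishes the proof.
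\end{proof}

\section{Further applications}
\label{applications}
\subsection{Exponential equations}
On a split torus, Frobenius is the $q$-th power map. So every subgroup is stable under it, and Theorem \ref{regularity} applies to all finitely generated subgroups.

\begin{proof}[Proof of Corollary \ref{skolem}]
The group $\Gamma$ is finitely generated by the unit theorem. Let $X\subseteq\Gm^s$ be the subscheme defined by the system. For a non-zero ideal $I$, the ring $R/I$ is finite. So the elements of $\widehat\Gamma$ that solve the system modulo $I$ form a closed set, and this set is non-empty by hypothesis. These sets have the finite intersection property, so they have a common element $\phi$. Then $\phi_v\in X(\OO_v)$ for all $v\notin S$. By Theorem \ref{regularity}, $\phi$ lies in the closure of $X(K)\cap\Gamma$, which is therefore non-empty.
\end{proof}

\subsection{Maps that respect linear equivalence}
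Zilber \cite{Zil14} used model theory to show that a curve of genus at least $2$ is determined, up to twisting, by the abstract group of points of its Jacobian together with the subset of points of the curve. His theorem concerns bijections. Maps that need not be bijective arise in the study of constant curves in \cite{CV22}. For these we obtain the following.

\begin{corollary}
\label{maps}
Let $C$ and $D$ be smooth, projective, geometrically integral curves over $k$, where $C$ has genus at least $2$. Let $\psi\colon D(\overline k)\to C(\overline k)$ be a map of sets which commutes with $F$ and takes linearly equivalent divisors to linearly equivalent divisors. Then $\psi=\sigma\circ f$ for a $k$-morphism $f\colon D\to C$ and an element $\sigma\in\Gal(\overline k/k)$.
\end{corollary}
\begin{proof}
Put $K=k(D)$. Embed the curves in their Jacobians $J_C$ and $J_D$ by divisor classes of degree one over $k$, which exist by F.~K.~Schmidt's theorem. Then $\psi$ is the restriction of a Galois-equivariant homomorphism $J_D(\overline k)\to J_C(\overline k)$, followed by translation by a point of $J_C(k)$.

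Tate's theorem states that $\mathrm{Hom}_k(J_D,J_C)\otimes\Z_\ell=\mathrm{Hom}_k(J_D[\ell^\infty],J_C[\ell^\infty])$ for every prime $\ell$, including $\ell=p$ \cite{WM71}. Over a perfect field, the \'etale part of a $p$-divisible group is a direct summand. So our homomorphism is induced by an element of $\mathrm{Hom}_k(J_D,J_C)\otimes\widehat\Z$. Hence there is $\phi\in\widehat{J_C(K)}$ whose reduction at every $x\in D(\overline k)$ is $\psi(x)$.

Replace $\phi$ by $\lim_nF^{n!}\phi$, which has the same reductions. Now $\phi_v$ is the constant lift of its reduction, so $\phi_v\in C(\OO_v)$ for all $v$. By Theorem \ref{regularity}, for each $n$ there is a morphism $f_n\in C(K)$ that agrees with $\psi$ on $D(\mathbb{F}_{q^{n!}})$.

The curve $D$ has only finitely many Frobenius twists, and by de Franchis' theorem each has only finitely many separable non-constant maps to $C$. So $f_n=F^{j_n}\circ g_n$, with $g_n$ in a finite set. Pass to a subsequence on which $g_n$ is a fixed morphism $f$, and $F^{j_n}$ converges to some $\sigma\in\Gal(\overline k/k)$. Then $\psi=\sigma\circ f$.
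\end{proof}

\begin{remark}
The method does not reach non-isotrivial abelian varieties, which have no Frobenius endomorphism, and \cite[Conjecture C]{PV10} is not proved here in that generality. Nor does it reach number fields. We needed the places with a prescribed annihilator to have total degree comparable to $|P|$. The analogous statement over $\mathbb{Q}$ already fails for the point $(2,3)\in\Gm^2$, because $\log\gcd(2^n-1,3^n-1)=o(n)$ \cite{BCZ03}.
\end{remark}

\end{document}
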